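\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\Qp}{\mathbb Q_p}\newcommand{\Zp}{\mathbb Z_p}\newcommand{\Cp}{\mathbb C_p}
\newcommand{\Fb}{\overline{\mathbb F}_p}\newcommand{\rbar}{\overline r}
\newcommand{\bV}{\mathbb V}\newcommand{\bU}{\mathbf U}\newcommand{\bB}{\mathbf B}
\newcommand{\tG}{\widetilde{\mathbb G}}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}\newcommand{\cT}{\mathcal T}\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
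\newcommand{\cZ}{\mathcal Z}\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}\newcommand{\fn}{\mathfrak n}\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spa}{Spa}\DeclareMathOperator{\Spd}{Spd}\DeclareMathOperator{\Gal}{Gal}
\newcommand{\Sh}{\mathrm{Sh}}\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Bun}{\mathrm{Bun}}\newcommand{\Igs}{\mathrm{Igs}}

\title[Local-global compatibility at inert places]{Whittaker vectors in characteristic $p$ and mod-$p$ local-global compatibility at inert places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F/F^+$ be a CM extension and let $\fp$ be a place of $F^+$ over an odd prime $p$, unramified over $\Q$ and inert in $F$. Let $\rbar$ be an absolutely irreducible mod-$p$ Galois representation occurring in the cohomology of a compact $\mathrm U(n-1,1)$ Shimura variety whose group is quasi-split at $\fp$. Suppose that the localized cohomology lies in the middle degree and that the Hecke eigenspace is $\rbar$-isotypic. We show that the action of the non-split $p$-adic unitary group on this eigenspace determines the restriction of $\rbar$ to the decomposition group at $\fp$. That restriction is arbitrary: it need not be generic, ordinary or Fontaine--Laffaille.
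\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and the main result}\label{sub:main}

Let $p$ be an odd prime. The mod-$p$ cohomology of a tower of Shimura varieties is expected to realize a local Langlands correspondence at $p$. For $\GL_2(\Qp)$ this is a theorem of Emerton \cite{Eme}, and Colmez's functor \cite{Col} recovers the local Galois representation from the representation of the group. For most other groups no correspondence has been defined. One can still ask whether the representation of the group remembers the local Galois representation. Work on this question has concentrated on split groups. Here we answer it for unramified non-split unitary groups in any number of variables.

Let $F/F^+$ be a CM extension with $F^+\neq\Q$. Let $\mathsf V$ be a hermitian space over $F$ of dimension $n\geq2$, of signature $(n-1,1)$ at one real place and definite at the others. The Shimura varieties $\Sh_U$ of $\Res_{F^+/\Q}\mathrm U(\mathsf V)$ are smooth and projective of dimension $n-1$ over $F$. Fix a place $\fp\mid p$ of $F^+$ which is unramified over $\Q$ and \emph{inert} in $F$, and put
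\[
E=F_\fp,\qquad G=\Res_{F^+_\fp/\Qp}\mathrm U(\mathsf V).
\]
We assume that $G$ is quasi-split, which is automatic for odd $n$.

Fix a level $U^\fp=U^pU'$ away from $\fp$, where $U^p$ is neat and $U'$ is a level at the other $p$-adic places. Consider the algebra of spherical Hecke operators at the good places which split in $F$. Let $\fm$ be a maximal ideal of it, attached to an absolutely irreducible representation $\rbar:\Gal_F\to\GL_n(\F)$ over a finite field of characteristic $p$. We normalize $\rbar$ to be the representation expected in cohomology. Put
\[
\Pi=\varinjlim_{U_\fp}H^{n-1}(\Sh_{U^\fp U_\fp,\overline F},\F)_\fm,\qquad
\pi(\rbar)=\Hom_{\Gal_F}(\rbar,\Pi[\fm]).
\]
These are admissible smooth representations of $G(\Qp)$.

\begin{thm}[Corollary~\ref{cor:main}]\label{thm:intro}
Suppose that
\begin{enumerate}[label=(\roman*)]
\item\label{h1} $\Pi\neq0$, and $H^i(\Sh_{U^\fp U_\fp,\overline F},\F)_\fm=0$ for all $i\neq n-1$ and all $U_\fp$;
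\item\label{h2} as a $\Gal_F$-module, $\Pi[\fm]$ is a direct sum of copies of $\rbar$.
\end{enumerate}
Then $\pi(\rbar)$ determines $\rbar|_{\Gal_E}$. More precisely, let $\rbar'$ come from a second global situation which satisfies the same assumptions and has the same $E$ and $n$. If $\pi(\rbar)\cong\pi(\rbar')$ as representations of $G(\Qp)$, then $\rbar|_{\Gal_E}\cong\rbar'|_{\Gal_E}$.
\end{thm}

\begin{rmk}
Neither hypothesis concerns $\rbar|_{\Gal_E}$. By Yang and Zhu \cite{YZ}, who extend \cite{CS}, the vanishing in \ref{h1} holds if $p>n$ and $\fm$ is generic at one odd auxiliary prime that is good and split in $F$. Hypothesis \ref{h2} holds when the localized cohomology in characteristic zero is a direct sum of copies of the Galois representations attached to its eigensystems \cite[\S5]{Sch18}. For the latter property see \cite{KSZ}, \cite{FN} and \cite[\S3.2]{LTXZZ}. Theorem~\ref{thm:main} is a version of our result which does not assume \ref{h2}.
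\end{rmk}

\begin{rmk}
The proof also applies when $\fp$ splits in $F$. It does not cover ramified places, the non-quasi-split group, or $p=2$. We do not address whether $\pi(\rbar)$ depends only on $\rbar|_{\Gal_E}$.
\end{rmk}

\subsection{Previous results}

Breuil and Diamond \cite{BD} recovered generic extension classes for $\GL_2$ over an unramified field from suitably normalized Hecke operators at $p$. Their method was carried over to ordinary representations for $\GL_3(\Qp)$, $\GL_n(\Qp)$ and $\mathrm{GSp}_4(\Qp)$ in \cite{HLM}, \cite{PQ} and \cite{EL}. Le, Le Hung, Morra, Park and Qian \cite{LLMPQ} treated all sufficiently generic Fontaine--Laffaille representations for $\GL_n$ over an unramified field.

A second method uses the Lubin--Tate tower. With it Scholze \cite{Sch18} settled the case of $\GL_2$ over any $p$-adic field. Liu \cite{Liu} and Liu--Qian \cite{LQ} obtained results for $\GL_n$, assuming multiplicity freeness at $p$ and flatness of completed homology over the Hecke algebra.

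For non-split unitary groups in two variables, Kozio\l{} and Morra studied Serre weights and Gelfand--Kirillov dimension under genericity hypotheses \cite{KM1,KM2}. We know of no earlier case of Theorem~\ref{thm:intro} for a non-split unitary group in three or more variables, even for $\mathrm U(2,1)$ over $\Qp$.

\subsection{Main ingredients in the proof}

Let $N$ be the unipotent radical of a Borel subgroup of $G$, let $C$ be the tilt of $\Cp$, and write $\pi=\Pi[\fm]$.

\subsubsection{A Whittaker functor}
The group $N(\Qp)$ has no nontrivial smooth character in characteristic $p$. It does have many continuous characters $\psi$ with values in $1+C^{\circ\circ}$. Each is smooth modulo a pseudo-uniformizer $\varpi$, and so defines a Whittaker module $W_\psi(\pi)$ over $\cO_C/\varpi$. As $\psi$ varies, these modules play the role of the $(\varphi,\Gamma)$-modules of Colmez \cite{Col}, Breuil \cite{Bre} and Z\'abr\'adi \cite{Zab}. The conjectures of \cite{BHHMS} predict, for $\GL_n$, that functors of this kind detect the Galois representation.

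\subsubsection{Exchanging two legs}
A character $\psi$ is a section of a vector bundle on the Fargues--Fontaine curve, and one of its components has a zero $x_2$. The Shimura variety lives over another point $x_1$ of the curve. We use the Igusa stack of \cite{Zha,DvHKZ} to show that the Whittaker module of the cohomology is symmetric in $x_1$ and $x_2$ (Theorem~\ref{thm:swap}). Its monodromy in $x_1$ is the Galois action on cohomology. Its monodromy in $x_2$ depends only on the action of $G(\Qp)$.

The main step is that only the open Schubert cell contributes. This is a mod-$p$ analogue of the vanishing behind the geometric Casselman--Shalika formula \cite{FGV}. For related Fourier transforms with $\ell$-adic coefficients see \cite{ALB}.

\subsubsection{Finiteness and non-vanishing}
The symmetry is useful only if $W_\psi(\pi)$ is nonzero and of finite rank. We first show that for every point $\xi$ of the characteristic variety of $\pi$, the pencil spanned by $\xi$ and its Frobenius twist consists of nilpotent matrices. The input is the infinitesimal character in families of Dospinescu--Pa\v sk\=unas--Schraen \cite{DPS}. Frobenius twists of symbols of Casimir elements appear in Ardakov--Wadsley \cite{AW}. Our computation is closest to that of Sorgdrager \cite{Sor}, who treats a single Banach representation of $\GL_2$.

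The result on pencils gives a Fredholm estimate on a space of super-H\"older vectors, a notion due to Berger and Rozensztajn \cite{BR}. It follows that the super-H\"older Whittaker vectors form a finite-dimensional space. A contraction argument shows that this space is nonzero. A $U_p$-operator composed with Frobenius acts on it bijectively, and its fixed vectors form a finite Galois module $\bV$ which computes $W_\psi(\pi)$ (Theorem~\ref{thm:W}).

\subsubsection{Conclusion}
Together these results show that $\pi$ determines the vector bundle attached to $\bV|_{\Gal_E}$ on the complement of finitely many points of the curve. The bundle determines the representation, because this open curve has only constant functions in characteristic $p$.

\subsection{Overview of the paper}
In \S\ref{sec:prel} we fix the local group, recall the global inputs and define the Whittaker functor. In \S\ref{sec:char} we bound the characteristic variety. In \S\ref{sec:vectors} we compute the Whittaker module at one character. The symmetry is proved in \S\ref{sec:geom}, which can be read independently of \S\S\ref{sec:char}--\ref{sec:vectors}. The main theorem is deduced in \S\ref{sec:LGC}.

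\subsection{Notation}
Let $k$ be the residue field of $E$ and $f=[E:\Qp]$. We regard $\F$ as a subfield of $\Fb\subset C$. By the Noether--Deuring theorem we may enlarge $\F$. We assume that $k\subset\F$ and that $q=\#\F=p^b$ with $b$ even. Put $\cO=W(\F)$.

Fix $\varrho\in\Cp$ with $\varrho^{p-1}=-p$, and $X\in C$ with $X^\sharp=\varrho$. The valuation of $C$ is normalized by $\val X=1$. The valuation of a set means the infimum of the valuations of its elements. The letter $\varpi$ denotes an arbitrary pseudo-uniformizer of $C$. The sign $\approx$ denotes an isomorphism of almost $\cO_C$-modules.

Pontryagin duals are right modules, so that $\langle mg,v\rangle=\langle m,gv\rangle$. On a diamond, $\cO^+\subset\cO^\flat$ are the structure sheaves in characteristic $p$.

\section{Preliminaries}\label{sec:prel}

From now on we assume hypothesis \ref{h1} of Theorem~\ref{thm:intro}.

\subsection{The local group}\label{sub:group}

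Choose a reductive model of $G$ over $\Zp$, with opposite Borel subgroups $B=TN$ and $B^-$. Over $\cO_E$ the group $G$ is a product of copies of $\GL_n$, and we take $B$ to be upper triangular. Let $\Delta$ be the set of simple roots of $G_E$.

Let $\fg\supset\fn$ be the Lie algebras of $G$ and $N$ over $\Zp$. The grading by height $\fg=\bigoplus_h\fg_h$ is defined over $\Zp$. We put $\fa=\fg_1=\fn/[\fn,\fn]$, so that $\fa[1/p]$ is a quotient of $N(\Qp)$. The trace form identifies $\fg^*$ with $\fg$ and $\fa^*$ with $\fg_{-1}$. For $\xi\in\fg^*\otimes\Fb$, define $\xi^{(p)}$ by $\xi^{(p)}(x)=\xi(x)^p$ for $x\in\fg$.

Let $\mu$ be the dominant cocharacter indexing the target of the Hodge--Tate period map. It is $(1,0,\dots,0)$ or $(0,\dots,0,-1)$, according to convention, on the factor given by $F_\fp^+\subset E$. It is trivial on the other factors. Let $\alpha_0$ be the unique simple root with $\langle\alpha_0,\mu\rangle=1$.

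Lang's theorem, applied to the torus $\mathbb G_m^\Delta$ with its twisted Frobenius, gives $c\in\fa^*\otimes\Fb$ with all components $c_\alpha$ nonzero and
\begin{equation}\label{eq:c}
\text{the ratios }(c^{(p)})_\alpha/c_\alpha\ (\alpha\in\Delta)\text{ pairwise distinct},\qquad (c^{(p)})_{\alpha_0}=c_{\alpha_0}.
\end{equation}
We fix $c$, assume it is defined over $\F$, and view it as a linear form on $\fn$.

Let $\tau=2\rho^\vee(p^{b/2})\in T(\Qp)$, where $2\rho^\vee$ is the sum of the positive coroots. It acts on $\fg_h$ by $q^h$. For $j\in\Z$ put $N_j=\tau^{-j}N(\Zp)\tau^j$. These groups increase with $j$ and exhaust $N(\Qp)$.

Finally let $K=\exp(p^2\fg)$, let $\Lambda=\F[[K]]$, and let $I$ be its augmentation ideal. Sending $x$ to $\exp(p^2x)-1$ identifies $\gr_I\Lambda$ with the ring of polynomial functions on $\fg^*\otimes\F$.

\subsection{The Hecke algebra and the infinitesimal character}

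Let $\widetilde M$ be the Pontryagin dual of $\varinjlim H^{n-1}(\Sh_{U^\fp U_\fp,\overline F},\cO[1/p]/\cO)_\fm$. By \ref{h1} and the Hochschild--Serre spectral sequence, it is finite free over $\cO[[H]]$ for every open pro-$p$ subgroup $H\subset G(\Qp)$. Moreover $M=\widetilde M/p$ is the dual of $\Pi$.

Let $V$ be an irreducible algebraic representation of $G$. The Hecke algebra acts semisimply on the cohomology with coefficients in $V$, by Matsushima's formula. Each eigensystem has an attached Galois representation. Its labelled Hodge--Tate weights at $\fp$ are given by the infinitesimal character of $V$, up to a sign and a fixed shift; see \cite[\S3.2]{LTXZZ} and the references there.

Since $\rbar$ is absolutely irreducible, these representations interpolate to a deformation of $\rbar$ over the completed Hecke algebra of $\widetilde M$. That algebra is therefore Noetherian. We write it as a quotient of $P=\cO[[y_1,\dots,y_s]]$, where the $y_i$ are Hecke operators in $\fm$. Thus $\pi=\Pi[\fm]$ is the common kernel of the $y_i$.

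Let $P^{\rm rig}$ be the ring of analytic functions on the open unit polydisc with coordinates $y_i$. Let $D(K)$ be the locally analytic distribution algebra over $\cO[1/p]$.

\begin{prop}[Dospinescu--Pa\v sk\=unas--Schraen]\label{prop:DPS}
For every $z$ in the centre of the enveloping algebra of $\fg\otimes\cO[1/p]$, there is $f_z\in P^{\rm rig}$ such that $z-f_z$ annihilates
$\widetilde M\otimes_{P[[K]]}(P^{\rm rig}\widehat\otimes D(K))$.
\end{prop}

\begin{proof}
The Sen polynomials of the deformation of $\rbar$ define a homomorphism $z\mapsto f_z$. The facts just recalled are the three hypotheses of \cite[Theorem 1.1]{DPS}: projectivity over $\cO[[K]]$, reducedness of the classical Hecke algebras, and agreement with the infinitesimal character at classical points. The displayed assertion is the statement in families from which that theorem is deduced; see \cite[\S1.3]{DPS}.
\end{proof}

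\subsection{The Igusa stack}\label{sub:igusa}

Let $S=\Spa(R,R^+)$ be a strictly totally disconnected perfectoid space over $C$. Let $\cX_S=\cY_S/\varphi^{\Z}$ be its Fargues--Fontaine curve over $\Qp$ \cite[Chapter II]{FS}. Let $\bB(S)$ be the ring of functions on $\cY_S$; it is an $E$-algebra.

A \emph{leg} is a $k$-morphism $x:S\to\Spd\Cp$. It need not be the structure map of $S$. It defines an untilt $S^\sharp$ over $\Cp$, hence a divisor $D_x$ in $\cY_S$ and in $\cX_S$. The group
\[
\Gamma=\Gal_E\times\Z
\]
acts on legs, with $1\in\Z$ acting by $\varphi^f$. This action does not change the divisor in $\cX_S$.

Let $\Sh_x$ be the pullback along $x$ of the diamond $\varprojlim_{U_\fp}\Sh_{U^\fp U_\fp,E}$. Let $\Gr_x$ be the Schubert variety of type $\mu$ in the $B_{\rm dR}^+$-affine Grassmannian at $D_x$. It is a projective space over $S^\sharp$. Beauville--Laszlo gluing maps it to the stack $\Bun_G$ of $G$-bundles on the curve.

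We use the main geometric theorem of \cite{DvHKZ}, in the form axiomatized in \cite[Definition 5.4]{Kim}. After dividing by $U^\fp$ and passing to $S$, it provides a v-stack $\Igs\to\Bun_G$, independent of $x$, with
\begin{equation}\label{eq:igusa}
\Sh_x=\Igs\times_{\Bun_G}\Gr_x.
\end{equation}
The group $G(\Qp)$ acts through the second factor, and Hecke correspondences away from $p$ act through the first. Moreover, the absolute Frobenius of $\Igs$ induces the identity of the fibre product.

In particular $\Sh_{gx}=\Sh_x$ for $g\in\Gamma$. By the last property, for $g\in\Z$ this identification is induced by a power of the absolute Frobenius of the Shimura variety.

\begin{lemma}\label{lem:comparison}
A leg $x$ induces equivariant isomorphisms
\[
H^{n-1}(\Sh_x,\cO^+/\varpi)_\fm\approx\Pi\otimes_\F R^+/\varpi,\qquad H^i(\Sh_x,\cO^+/\varpi)_\fm\approx0\quad(i\neq n-1).
\]
Replacing $x$ by $gx$ changes the first by the action on $\Pi$ of the image of $g$ in $\Gal_E$.
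\end{lemma}

\begin{proof}
Since $S$ is strictly totally disconnected, it suffices to check the first assertion on the stalks of $S$. At finite level, and for $\varpi^\sharp$ dividing $p$, it is the primitive comparison theorem \cite[Theorem 5.1]{Sch13}. The general case follows by d\'evissage in $\varpi$ and passage to the limit. The second assertion holds because absolute Frobenius acts trivially on \'etale cohomology with constant coefficients.
\end{proof}

\subsection{The Whittaker functor}\label{sub:W}

Let $\tG$ be the sheaf $S\mapsto1+R^{\circ\circ}$. The map $\eta\mapsto\log[\eta]$ identifies $\tG(S)$ with $\bB(S)^{\varphi=p}=H^0(\cX_S,\cO(1))$. Hence an element
\[
t\in\fa^*\otimes\bB(S)^{\varphi=p}=\Hom(\fa\otimes\cO_{\cX_S},\cO(1))
\]
defines a character $\psi_t:N(\Qp)\to\tG(S)$, which is smooth modulo $\varpi$. It has components $t_\alpha\in\bB(S)$ for $\alpha\in\Delta$. We call $t$ \emph{nondegenerate at $x$} if every $t_\alpha$ is invertible along $D_x$.

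For a smooth $\F$-representation $\sigma$ of $G(\Qp)$, put
\[
W_t(\sigma)=\varinjlim_j\,(\sigma\otimes_\F R^+/\varpi)^{N_j=\psi_t}.
\]
The transition maps are $\sum_{g\in N_{j+1}/N_j}\psi_t(g)^{-1}g$. We suppress $S$ and $\varpi$ from the notation. The functor $W_t$ is left exact. The colimit may equally be taken over all compact open subgroups of $N(\Qp)$. So for $a\in T(\Qp)$, the action of $a^{-1}$ gives an isomorphism $W_t(\sigma)\to W_{t\circ\Ad a}(\sigma)$.

\section{The characteristic variety of a Hecke eigenspace}\label{sec:char}

Let $Z\subset\fg^*\otimes\Fb$ be the support of $\gr_I(\pi^\vee)$. In this section we show that only finitely many points of $Z$ restrict to $c$ on $\fn$.

\subsection{Nilpotent pencils}

\begin{prop}\label{prop:pencil}
If $\xi\in Z$, then every linear combination of $\xi$ and $\xi^{(p)}$ is nilpotent.
\end{prop}

\begin{proof}
Choose a basis $(x_i)$ of $\fg$ and put $b_i=\exp(p^2x_i)-1$. Elements of $P[[K]]$ are power series in the $y$'s and the $b$'s. We first put a presentation of $\widetilde M$ in a convenient form.

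Filter $M$ by powers of $(y_1,\dots,y_s)$, and then filter each graded piece $I$-adically. The result is a finitely generated bigraded module $Q$ over a commutative polynomial ring $\F[\bar y,\bar b]$, and $Q/(\bar y)=\gr_I(\pi^\vee)$. Choose an exact sequence
\[
Q_2\to Q_1\to Q_0\to Q\to0
\]
with the $Q_i$ finite free and bigraded, and $Q_0$ generated in bidegree $(0,0)$.

Free resolutions lift along complete filtrations. We apply this to the $I$-adic, the $y$-adic and the $p$-adic filtration in turn; the last step uses that $\widetilde M$ is $p$-torsion free. We obtain an exact sequence
\[
\widetilde Q_2\to\widetilde Q_1\to\widetilde Q_0\to\widetilde M\to0
\]
with the $\widetilde Q_i$ finite free over $P[[K]]$. Each matrix entry of $\widetilde Q_\bullet$ is a lift of the corresponding entry of $Q_\bullet$, say of bidegree $(i,j)$, plus further monomials. Each further monomial is divisible by $p$, or has $y$-degree $>i$, or has $y$-degree $i$ and $b$-degree $>j$.

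Fix an integer $l\geq2$ larger than all the $i+1$ which occur. For an integer $m$ put $\beta=1/(p^m(p-1))$, and take $m$ so large that $|j|\beta<1/l$ for all the $j$ which occur. Give $p$, $y_i$ and $b_i$ the valuations $1$, $1/l$ and $\beta$. Let $A_m$ be the completion of $P[[K]][1/p]$ for this valuation. As in \cite[Theorem 4.5]{ST},
\[
\gr A_m=\F[\varepsilon^{\pm1},\bar y,\bar b],
\]
where $\varepsilon$ is the symbol of $p$.

By the choice of $l$ and $m$, the further monomials all have valuation greater than $i/l+j\beta$. So the associated graded complex of $\widetilde Q_\bullet\otimes A_m$ is $Q_\bullet[\varepsilon^{\pm1}]$. This is exact at $Q_1$, so $\widetilde Q_1\otimes A_m\to\widetilde Q_0\otimes A_m$ is strict. Therefore
\begin{equation}\label{eq:gr}
\gr(\widetilde M\otimes A_m)=Q[\varepsilon^{\pm1}]\qquad\text{for all large }m.
\end{equation}

Now let $\chi\in\mathrm{Sym}^e(\fg\otimes\cO)$, with $e\geq1$, be a coefficient of the characteristic polynomial on one of the factors $\mathfrak{gl}_n$. Let $z$ be $p^{2e}$ times its symmetrization. Then $z$ is central, and it equals $\chi(\log(1+b))$ plus a fixed polynomial of degree $<e$ in the $\log(1+b_i)$.

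In the series $\log(1+b_i)$ exactly two terms have minimal valuation, those of degrees $p^m$ and $p^{m+1}$. That valuation is $1/(p-1)-m$, and the symbol is
\[
\varepsilon^{-m}\big(\bar b_i^{\,p^m}+\varepsilon^{-1}\bar b_i^{\,p^{m+1}}\big).
\]
The valuation of $f_z$ does not depend on $m$, because $l$ is fixed. Hence for large $m$ the symbol of $z-f_z$ is $\varepsilon^{-me}\chi(\bar b^{\,p^m}+\varepsilon^{-1}\bar b^{\,p^{m+1}})$.

By Proposition~\ref{prop:DPS} and \eqref{eq:gr}, this symbol annihilates $Q[\varepsilon^{\pm1}]$. So each of its coefficients in $\varepsilon$ annihilates $Q$, and vanishes on $Z$. This holds for every $\chi$. The proposition follows on extracting $p^m$-th roots, since the nilpotent cone is closed and defined over $\F_p$.
\end{proof}

\subsection{A finite fibre}

\begin{prop}\label{prop:fibre}
The set $\{\xi\in Z:\xi|_\fn=c\}$ is finite.
\end{prop}

\begin{proof}
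Let $\xi$ be in this set. Work in one factor $\mathfrak{gl}_n$, with standard basis $e_1,\dots,e_n$ of the underlying space. Put
\[
\xi(z)=z_0\xi+z_1\xi^{(p)},\qquad c(z)=z_0c+z_1c^{(p)}.
\]
Then $\xi(z)$ is nilpotent and $\xi(z)-c(z)$ is upper triangular. The subdiagonal entries $l_1,\dots,l_{n-1}$ of $c(z)$ are linear forms in $z$, pairwise coprime by \eqref{eq:c}.

Where $l_j$ vanishes, $\xi(z)$ preserves the span of $e_1,\dots,e_j$, and so $\xi(z)^je_1=0$ there. Hence $\xi(z)^ie_1$ is divisible by $l_1\cdots l_i$. It is homogeneous of degree $i$, so
\[
\xi(z)^ie_1=l_1\cdots l_i\,g_{i+1}
\]
for a constant vector $g_{i+1}$. The matrix $g$ with columns $g_1,\dots,g_n$ is upper unipotent, and $\xi(z)g=g\,c(z)$.

Doing this in every factor gives $g\in N(\Fb)$ with $\xi=\Ad(g)c$ and $\xi^{(p)}=\Ad(g)c^{(p)}$. The centralizer of $c^{(p)}$ is lower triangular, so it meets $N$ trivially. Applying Frobenius to the first equation now shows that $g$ is fixed by Frobenius. Thus $g\in N(\F_p)$.
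\end{proof}

\section{Whittaker vectors}\label{sec:vectors}

In this section $S=\Spa C$. We fix $t$ such that $\psi=\psi_t$ satisfies
\begin{equation}\label{eq:psi}
\psi(\exp(p^2x))\equiv1+c(x)X\pmod{XC^{\circ\circ}}\qquad(x\in\fn),
\end{equation}
and we compute $W_t(\pi)$.

\subsection{A Fredholm estimate}

Let $\widehat\Pi=\Hom_{\rm cont}(M,C)$ be the completion of $\Pi\otimes_\F C$. It carries the $G(\Qp)$-invariant valuation $\val v=\val v(M)$. For $\lambda>0$ put
\[
a_d(v)=\val(I^dv)=\val v(MI^d),\qquad \val_\lambda(v)=\inf_{d\geq0}\,(a_d(v)-\lambda d).
\]
The sequence $a_d(v)$ is nondecreasing and tends to infinity. The vectors with $\val_\lambda(v)>-\infty$ form a Banach space $\cS_\lambda$.

Choose a basis $x_1,\dots,x_D$ of $\fn$ with $c(x_1)\neq0$, and put $n_i=\exp(p^2x_i)$. Choose a finite set of topological generators of $N_0$ containing the $n_i$. Let $J$ be the finite set of operators consisting of the $y_i$ and of the $g-\psi(g)$, for $g$ one of these generators. Since $N_0$ normalizes $K$, neither $\cO_C[N_0]$ nor the $y_i$ decrease $\val_\lambda$.

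\begin{prop}\label{prop:fredholm}
There are $\lambda\in(1/2,1)$, a finite set $\Xi\subset M$ and a constant $A$ such that
\[
\val_\lambda(v)\geq\min\{\val_\lambda(Jv),\ \val v(\Xi)\}-A\qquad\text{for all }v\in\cS_\lambda.
\]
\end{prop}

\begin{proof}
Put $Y=(n_1-1)/c(x_1)$ and $L_i=n_i-1-c(x_i)Y$. Let $Q$ be the quotient of $\gr_I(\pi^\vee)$ by the symbols of the $L_i$. By Proposition~\ref{prop:fibre}, $Q/(Y-1)=\varinjlim(Q_d,Y)$ is finite-dimensional. The $Y$-power torsion of $Q$ is killed by some $Y^e$ with $e\geq1$. So there is $d_0$ with $Y^eQ_d\subset Y^{e+1}Q_{d-1}$ for $d\geq d_0$.

Apply the Artin--Rees lemma to $\sum y_iM\subset M$. After enlarging $d_0$, we get a constant $d_1\leq d_0$ such that for $d\geq d_0$
\begin{equation}\label{eq:relation}
MI^dY^e\subset MI^{d-1}Y^{e+1}+\sum_iMI^{d+e-1}L_i+MI^{d+e+1}+\sum_iy_iMI^{d-d_1}.
\end{equation}

Let $v\in\cS_\lambda$ be nonzero, and put $w=\val_\lambda(v)$ and $\delta=\val_\lambda(Jv)$. Modulo $\cO_C[N_0]Jv$, the operator $Y$ acts on $v$ by a scalar of valuation $1$, by \eqref{eq:psi}. Likewise each $L_i$ acts by a scalar of valuation at least $1+\kappa$, for a fixed $\kappa>0$. Evaluating $v$ on \eqref{eq:relation} gives
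\[
e+a_d\geq\min\{e+1+a_{d-1},\ 1+\kappa+a_{d+e-1},\ a_{d+e+1},\ \delta+\lambda(d-d_1)\}.
\]
Since $a_j\geq w+\lambda j$ for all $j$, we obtain, for $d\geq d_0$ and $\lambda<1$,
\[
a_d-\lambda d\geq\min\{w+1-\lambda,\ w+\kappa-(1-\lambda)(e-1),\ w+1-(1-\lambda)(e+1),\ \delta-e-d_1\}.
\]
Choose $\lambda<1$ so close to $1$ that the first three terms exceed $w$.

Suppose that $w<\delta-e-d_1$. Then $\inf_{d\geq d_0}(a_d-\lambda d)>w$. So $w=a_d-\lambda d$ for some $d<d_0$, and for this $d$ we have $a_d<a_{d_0}$. Let $\Xi$ lift a basis of $M/MI^{d_0}$. Then $a_d\geq a_0\geq\min\{\val v(\Xi),a_{d_0}\}$. Hence $a_d\geq\val v(\Xi)$, and $w\geq\val v(\Xi)-d_0$.
\end{proof}

Fix such a $\lambda$ and write $\cS=\cS_\lambda$. A \emph{Whittaker vector} is an element $v\in\cS$ with $gv=\psi(g)v$ for all $g\in N_0$. Let $\cD\subset\cS$ be the common kernel of $J$. It consists of the Whittaker vectors killed by $\fm$.

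\begin{cor}\label{cor:closed}
The space $\cD$ is finite-dimensional over $C$. There is a constant $A'$ such that for every $v\in\cS$ there is $v'\in\cD$ with $\val_\lambda(v-v')\geq\val_\lambda(Jv)-A'$.
\end{cor}

\begin{proof}
By Proposition~\ref{prop:fredholm}, the map $\cS\to\cS^J$ is a closed embedding on the subspace where $v(\Xi)=0$. That subspace is closed and of finite codimension. So the map has finite-dimensional kernel and closed image. Apply the open mapping theorem.
\end{proof}

\subsection{Contraction and non-vanishing}

Put $K^-=K\cap B^-(\Qp)$, and let $I_-$ be the augmentation ideal of $\F[[K^-]]$.

\begin{lemma}\label{lem:lift}
Every element of $(\Pi\otimes\cO_C/\varpi)^{N_0=\psi}$ lifts to a Whittaker vector $v$ with $\val v\geq0$. Nonzero Whittaker vectors exist.
\end{lemma}

\begin{proof}
The module $M$ is nonzero and free over $\F[[KN_0]]$, and $KN_0=K^-N_0$. So an eigenvector modulo $\varpi$ is a tuple of functions $ag\mapsto v_0(a)\psi(g)$, with $v_0$ locally constant on $K^-$. Lift the finitely many values of $v_0$ to $\cO_C$.

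The ideal $I^d$ is topologically spanned by the products $\beta\prod_i(n_i-1)^{\gamma_i}$ with $\beta\in I_-^j$ and $j+\sum\gamma_i\geq d$. On such a product the lifted functions have valuation at least $\sum\gamma_i$, and they vanish once $j$ exceeds a constant. As $N_0$ normalizes $I$, it follows that $a_d(v)-d$ is bounded below.
\end{proof}

Let $\Phi$ be the $q$-th power map of $C$, acting on $\widehat\Pi$ through the coefficients, and put $\Theta=\tau\Phi$. We have $\psi(\tau g\tau^{-1})=\psi(g)^q$. So $\Theta$ carries $\psi$-eigenvectors of $N_j$ to $\psi$-eigenvectors of $N_{j-1}$.

\begin{lemma}\label{lem:contract}
For each $j\geq1$ there is a constant $B_j$ such that every Whittaker vector $v$ satisfies
\[
\val_\lambda(\Theta^jv)\geq q^j\val_{\lambda/q^j}(v)-B_j.
\]
\end{lemma}

\begin{proof}
Put $v'=\Theta^jv$, $a_d^-=\val(I_-^dv')$ and $w=q^j\val_{\lambda/q^j}(v)$. Since $\tau^{-j}K^-\tau^j\subset K^-$, we have $a_d^-\geq q^ja_d(v)\geq w+\lambda d$.

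Let $m=q^{jn}$. Then $n_i^m\in N_{-j}$, so $(n_i-1)^m$ acts on $v'$ by a scalar of valuation at least $m$. Since $\gr_I\Lambda$ is commutative, for $d>mD$ we have
\[
I^d\subset\sum_iI^{d-m}(n_i-1)^m+\Lambda I_-^{d-mD}+I^{d+1}.
\]
Iterating this inclusion in its last term gives
\[
a_d(v')\geq\min\{a_{d-m}(v')+m,\ a^-_{d-mD}\}.
\]
For $d\leq mD$ we have $a_d(v')\geq a_0^-\geq w$. By induction $a_d(v')\geq w+\lambda d-mD$ for all $d$.
\end{proof}

\begin{prop}\label{prop:nonzero}
The space $\cD$ is nonzero.
\end{prop}

\begin{proof}
Suppose that $\cD=0$. By Corollary~\ref{cor:closed}, for each $v'\in\cS$ and each $m$ there is a product $\omega$ of $m$ elements of $J$ with
\begin{equation}\label{eq:upper}
\val_\lambda(\omega v')\leq\val_\lambda(v')+mA'.
\end{equation}
The $y_i$ act nilpotently on the finite module $M/MI$. So there is $r$ such that every monomial $y^\beta$ maps $M$ into $MI^{\lfloor|\beta|/r\rfloor}$. Choose $j$ with $q^j\lambda/r>A'$. Take $v'=\Theta^jv$, where $v$ is a nonzero Whittaker vector.

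After twisting by $\psi^{-1}$, the group $N_0$ acts on the span of $N_0v'$ through a finite $p$-group. So there is $e$ such that any product of $e$ operators $g-\psi(g)$ kills $v'$. These operators commute with the $y_i$. Hence, if $\omega v'\neq0$, then $\omega$ contains a monomial $y^\beta$ with $|\beta|\geq m-e$. By Lemma~\ref{lem:contract},
\[
\val_\lambda(\omega v')\geq\val_\lambda(\Theta^jy^\beta v)\geq q^j\big(\val_\lambda(v)+\lambda\lfloor(m-e)/r\rfloor\big)-B_j.
\]
For large $m$ this contradicts \eqref{eq:upper}.
\end{proof}

\subsection{The operator $\bU$}

For a Whittaker vector $v$ put
\[
\bU v=\sum_{g\in N_0/N_{-1}}\psi(g)^{-1}g\,\Theta v.
\]
This is again a Whittaker vector. The operator $\bU$ is $\Phi$-semilinear and commutes with the $y_i$ and with $\Gal_F$. We have $qa_d-\lambda d\geq(a_d-\lambda d)+(q-1)a_0$. So Lemma~\ref{lem:contract} gives
\begin{equation}\label{eq:U}
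\val(\bU v)\geq q\val v,\qquad \val_\lambda(\bU v)\geq\val_\lambda(v)+(q-1)\val v-B_1.
\end{equation}

\begin{prop}\label{prop:injective}
The operator $\bU$ is injective on Whittaker vectors.
\end{prop}

\begin{proof}
We separate the terms of $\bU v$ by their eigenvalues under certain limit operators. For $x=\sum_hx_h\in\fg[1/p]$, define a $C$-linear operator
\[
\partial_x=\lim_{j\to\infty}X^{-q^j}\big(\exp(q^jp^2x)-1\big)
\]
on the subspace of $\widehat\Pi$ where the limit exists.

\emph{Step 1. Let $v$ be a Whittaker vector. Suppose that $x_1\in\fg_1$ and that $x_h\in p\fg_h$ for $h\leq0$. Then $\partial_xv=c(x_1)v$.}

Let $x^+=\sum_{h\geq1}x_h$. For large $j$, the Campbell--Hausdorff formula gives $\exp(q^jp^2x)=g_j\exp(q^jp^2x^+)$, where $g_j$ is a $pq^j$-th power in $K$. By \eqref{eq:psi}, the second factor acts on $v$ by the scalar
\[
\psi(\exp(p^2x_1))^{q^j}=1+c(x_1)X^{q^j}+o(X^{q^j}).
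\]
The first factor satisfies $\val((g_j-1)v)\geq\val_\lambda(v)+\lambda pq^j$. Since $\lambda p>1$, the claim follows.

\emph{Step 2.} For real $r\in[0,b]$, let $N^r\subset N_0$ be the group of matrices whose entries of height $h$ have $p$-adic valuation at least $hr$. Thus $N^0=N_0$ and $N^b=N_{-1}$. Define $N^{r+}$ by strict inequalities for $h\geq1$. Let $L^r\subset\fg[1/p]$ be the lattice of matrices whose entries of height $h$ have valuation at least $(h-1)r$. It is stable under $N^r$.

Let $r<b$ and $x\in L^r$. Then $x'=q\Ad(\tau^{-1})x$ has components $q^{1-h}x_h$, so it satisfies the hypothesis of Step 1. Hence $\partial_x\Theta v=\Theta\partial_{x'}v=c(x_1)\Theta v$. For $g\in N^r$ it follows that
\[
\partial_x(g\Theta v)=\chi_g(x)\,g\Theta v,\qquad\text{where }\chi_g(x)=c\big((\Ad(g^{-1})x)_1\big).
\]

\emph{Step 3. For $g\in N^r$, we have $\chi_g=\chi_1$ on $L^r$ if and only if $g\in N^{r+}$.}

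The condition is clearly sufficient. Conversely, suppose $g\notin N^{r+}$. Let $h\geq1$ be the least height at which $g$ has an entry of valuation exactly $hr$. Let $\bar g\neq0$ be the reduction of $p^{-hr}$ times the part of $g$ of height $h$. For $x'\in\fg_{1-h}$, the element $x=p^{-hr}x'$ lies in $L^r$, and
\[
\chi_g(x)-\chi_1(x)=-c([\bar g,x'])=-\mathrm{tr}([c,\bar g]x').
\]
The centralizer of $c$ is lower triangular, so $[c,\bar g]$ is a nonzero element of height $h-1$. The right side is therefore nonzero for some $x'$.

\emph{Step 4.} Put $\Sigma^r=\sum_{g\in N^r/N^b}\psi(g)^{-1}g\Theta v$. Joint eigenvectors with distinct eigenvalues are linearly independent. So if $r<b$ and $\Sigma^r=0$, Steps 2 and 3 show that the partial sum over $N^{r+}/N^b$ vanishes. The filtration $(N^r)$ has finitely many steps. Hence $\bU v=\Sigma^0=0$ implies $\Theta v=\Sigma^b=0$, and so $v=0$.
\end{proof}

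Thus $\bU$ is a semilinear bijection of the finite-dimensional space $\cD$. Define
\[
\bV=\cD^{\bU=1}.
\]
By Lang's theorem $\cD=\bV\otimes_\F C$. So $\bV$ is a nonzero finite-dimensional representation of $\Gal_F$ over $\F$. Multiplying by a small scalar and reducing modulo a small $\varpi$ embeds $\bV$ in $\pi\otimes\cO_C/\varpi$. As a $\Gal_F$-module, the target is a direct sum of copies of $\pi$. In particular $\bV$ is continuous.

\subsection{The Whittaker module}

\begin{thm}\label{thm:W}
There are $\Gal_F$-equivariant isomorphisms $\bV\otimes_\F\cO_C/\varpi\approx W_t(\pi)$, compatible as $\varpi$ varies.
\end{thm}

\begin{proof}
The operator $\Theta^j$ identifies $(\pi\otimes\cO_C/\varpi)^{N_j=\psi}$ with $(\pi\otimes\cO_C/\varpi^{q^j})^{N_0=\psi}$. Hence
\[
W_t(\pi)=\varinjlim_j\,(\pi\otimes\cO_C/\varpi^{q^j})^{N_0=\psi}.
\]
Here the transition maps are $\bU$, and $a\in\cO_C$ acts on the $j$-th term by $a^{q^j}$.

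Let $(v_i)$ be a basis of $\bV$. For $a_i\in C^{\circ\circ}$, the vectors $\sum a_i^{q^j}v_i$ are integral for large $j$ and compatible under $\bU$. This defines a linear map $\bV\otimes C^{\circ\circ}\to W_t(\pi)$. All norms on $\cD$ are equivalent, so its kernel lies between $\bV\otimes\varpi C^{\circ\circ}$ and $\bV\otimes\varpi\cO_C$. It remains to show that the cokernel is almost zero.

Take a class in the term of index $j_0$, and put $\varpi_0=\varpi^{q^{j_0}}$ and $l=\val\varpi_0$. By Lemma~\ref{lem:lift} it lifts to a Whittaker vector $v$ with $\val v\geq0$, and then $\val(y_iv)\geq l$. Iterating \eqref{eq:U} gives
\[
\val_\lambda(y_i\bU^jv)\geq\val_\lambda(y_iv)+(q^j-1)l-jB_1.
\]
By Corollary~\ref{cor:closed}, there are $v'_j\in\cD$ with $\val(\bU^jv-v_j')\geq q^jl-O(j)$. In particular $v'_j$ is integral for large $j$. Write $v_j'=\sum_ia_{ij}^{q^j}v_i$. Then $\val a_{ij}\geq-O(q^{-j})$.

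Let $a\in C^{\circ\circ}$. For large $j$ we have $aa_{ij}\in C^{\circ\circ}$ and
\[
a^{q^j}\bU^jv\equiv\sum_i(aa_{ij})^{q^j}v_i\pmod{\varpi_0^{q^j}}.
\]
So $a^{1/q^{j_0}}$ times our class lies in the image.
\end{proof}

\section{Whittaker coefficients of cohomology}\label{sec:geom}

In this section we express $W_t(\Pi)$ as the cohomology of a stack which does not depend on the leg, and we deduce the symmetry. The space $S$ is as in \S\ref{sub:igusa}.

\subsection{Cohomology with compact support}

All diamonds whose cohomology we take are locally spatial and partially proper over $S$. For such a diamond $Y$, let $H^i_c(Y,-)$ be the derived functors of sections with quasi-compact support on the \'etale site; see \cite[\S18]{Sch17} and \cite[\S\S5.2--5.3]{Hub}. We use only properties which hold for arbitrary torsion sheaves. These are excision and compatibility with filtered colimits, with direct image under a proper map, and with extension by zero under a partially proper \'etale map. We do not use proper base change.

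A $\tG$-torsor defines an invertible $\cO^+/\varpi$-module. Every torsor below is induced from a torsor under a locally profinite group, through a character which is smooth modulo $\varpi$. So these modules are \'etale locally free. We normalize them so that the $\tG$-torsor induced by $\psi_t$ gives the sheaf $\cL_t$ of $\psi_t$-eigenvectors.

Suppose that $N(\Qp)$ acts on $Y$, that its compact subgroups act freely, and that $\cL$ is an equivariant sheaf. Put
\[
H_c^i([Y/N(\Qp)],\cL)=\varinjlim_jH^i_c(Y/N_j,\cL),
\]
where the transition maps are traces. We use the same notation for the groups $\Qp$ and $N(\Qp)^2$. Let $\mathbb G_a$ denote the additive group over the untilt given by a leg.

\begin{lemma}\label{lem:formal}
Let $h:Y\to Y'$ be a morphism and $\cL'$ an invertible $\cO^+/\varpi$-module on $Y'$.
\begin{enumerate}
\item If $h$ is an $N(\Qp)$-torsor, then $H^i_c([Y/N(\Qp)],h^*\cL')=H^i_c(Y',\cL')$. The same holds for $\Qp$-torsors.
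\item If $h$ is a $\mathbb G_a$-torsor, then $H_c^{i+2}(Y,h^*\cL')\approx H^i_c(Y',\cL')$, naturally.
\item Let $h$ be a $\mathbb G_a$-torsor and $\cL$ an invertible module on $Y$. If $H_c^*(-,\cL)\approx0$ on every geometric fibre of $h$, then $H^*_c(Y,\cL)\approx0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The maps $h_j:Y/N_j\to Y'$ are \'etale and partially proper. On stalks one sees that $\varinjlim_jh_{j!}h_j^*\cL'=\cL'$.

(2) and (3). Let $\iota:Y\to\overline Y$ be the inclusion into the associated $\mathbb P^1$-bundle $\bar h:\overline Y\to Y'$. Then $H^*_c(Y,-)=H^*_c(Y',R\bar h_*\iota_!-)$. \'Etale cohomology commutes with limits of spatial diamonds \cite[Proposition 14.9]{Sch17}. So the stalks of $R\bar h_*\iota_!$ are the compactly supported cohomology of the geometric fibres. This proves (3).

The comparison theorem for $\mathbb P^1$ and for a point gives
\[
R\bar h_*\iota_!h^*\cL'\approx\cL'\otimes R^2\bar h_*\F_p[-2].
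\]
The sheaf $R^2\bar h_*\F_p$ is trivialized by the class of the section at infinity, once a $p$-th root of unity in $\Cp$ is chosen. This proves (2).
\end{proof}

\begin{lemma}\label{lem:line}
Let $S=\Spa(C',C'^+)$ be a geometric point with a leg $x$. Taking sections in the exact sequence
\[
0\to\cO(1)\to\cO(1)(D_x)\to\cO(1)(D_x)|_{D_x}\to0
\]
gives a $\tG$-torsor over the affine line $\mathbb A^1$ over $S^\sharp$. The associated module $\cL$ satisfies $H^*_c(\mathbb A^1,\cL)\approx0$.
\end{lemma}

\begin{proof}
Choose $\epsilon\in\tG(C')$ such that $\log[\epsilon]$ cuts out $D_x$. Choose $\eta\in\tG(C')$ with $\eta\neq1$ and $|\eta-1|\notin|\epsilon-1|^{p^{\Z}}$. Then
\begin{equation}\label{eq:far}
|\eta^{\pm1}\epsilon^a-1|\geq|\eta-1|\qquad\text{for all }a\in\Qp.
\end{equation}
The map $\log[\eta]:\cO\to\cO(1)$ is an isomorphism near $D_x$. So our torsor is induced, along $a\mapsto\eta^a$, from the $\Qp$-torsor of sections of $\cO(D_x)$. The total space of the latter is the perfectoid open disc $\tG$, on which $a\in\Qp$ acts as multiplication by $\epsilon^a$.

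Put $\bar R=C'^+/\varpi$, and let $1+T$ be the coordinate on $\tG$. Embed $\tG$ in the perfection of the projective line. The cohomology of $\cO^+/\varpi$ is almost $\bar R$ on that line, and almost $\bar R[T^{-1/p^\infty}]$ on the complement of $\tG$, both in degree $0$. By excision, $H^*_c(\tG,\cO^+/\varpi)$ is almost concentrated in degree $1$, where it is
\[
\varinjlim_m\bar R((T_m))/\bar R[[T_m]],\qquad T_m=T^{1/p^m}.
\]

Send an element $h$ of the $m$-th term to the function $i\mapsto\mathrm{res}\,h(1+T_m)^{i-1}dT_m$ on $\Zp$. By Mahler's theorem, this identifies that term with the locally constant functions $\Zp\to\bar R$. Residues are invariant under change of variable. So $a\in\Qp$ acts on these functions as multiplication by $i\mapsto\epsilon^{\mp ai/p^m}$.

Now twist this action by $\eta$. The generator of $p^{-j}\Zp$, minus one, acts as multiplication by a function. By \eqref{eq:far}, the values of this function divide $(\eta-1)^{1/p^j}$. So the cohomology of $p^{-j}\Zp$ with these coefficients is killed by $(\eta-1)^{1/p^j}$, and its colimit over $j$ is almost zero. We conclude by the Hochschild--Serre spectral sequence and Lemma~\ref{lem:formal}(1).
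\end{proof}

\subsection{The Schubert cells}\label{sub:cells}

Let $\ell\in\bB(\Spa C)^{\varphi^f=p}$ be the Lubin--Tate period of $E$ for the uniformizer $p$ \cite[\S II.2.1]{FS}. For a leg $x$, let $\ell(x)\in\bB(S)$ be its pullback along $x$. It has simple zeros along the $\varphi^{f\Z}$-translates of $D_x$, and no others. There is a character $\chi:\Gamma\to E^\times$ with $\ell(gx)=\chi(g)\ell(x)$.

Fix $x$, and write $B^+_{\rm dR}$ for the completion along $D_x$. The space $\Gr_x$ is the disjoint union of the cells
\[
\Gr_{x,\nu}=N(B_{\rm dR}^+)\cdot\nu(\ell(x)),
\]
where $\nu$ runs over the Weyl conjugates of $\mu$. These are the usual cells of projective space, and $\Gr_{x,\mu}$ is the open one. Let $\Sh_{x,\nu}$ be the preimage of $\Gr_{x,\nu}$.

For a $T$-bundle $\cT$ on $\cX_S$, let $\Bun_N(\cT)$ be the stack of $B$-bundles together with an identification of the induced $T$-bundle with $\cT$. It classifies torsors under the twist of $N$ by $\cT$. Let $\cT_{x,\nu}$ be the modification of the trivial $T$-bundle by $\nu(\ell(x))$, and let $\cN_\nu$ be the corresponding twist of $N$. It equals $N$ away from $D_x$, and
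\[
\cN_\nu(B_{\rm dR}^+)=\nu(\ell(x))\,N(B_{\rm dR}^+)\,\nu(\ell(x))^{-1}.
\]
Let $\cN'_\nu$ be the group which equals $N$ away from $D_x$ and has $B_{\rm dR}^+$-points $N(B_{\rm dR}^+)\cap\cN_\nu(B_{\rm dR}^+)$.

Torsors under $N$ on the curve are the same as pro-\'etale $N(\Qp)$-torsors on the base, by \cite[Proposition II.2.5]{FS} and d\'evissage. Reductions of the trivial $N$-torsor to $\cN'_\nu$ are parametrized by $N(B_{\rm dR}^+)/\cN'_\nu(B_{\rm dR}^+)=\Gr_{x,\nu}$. Hence $[\Gr_{x,\nu}/N(\Qp)]$ is the stack of $\cN_\nu'$-torsors. Its map to $\Bun_G$ factors through
\begin{equation}\label{eq:h}
[\Gr_{x,\nu}/N(\Qp)]\longrightarrow\Bun_N(\cT_{x,\nu}).
\end{equation}
The fibre of \eqref{eq:h} is $\cN_\nu(B_{\rm dR}^+)/\cN'_\nu(B_{\rm dR}^+)$. This is a product of affine lines, one for each positive root $\gamma$ with $\langle\gamma,\nu\rangle=-1$. For $\nu=\mu$ there are no such roots, and \eqref{eq:h} is an isomorphism.

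\begin{prop}\label{prop:clean}
Let $t$ be nondegenerate at $x$, and let $\nu\neq\mu$. Then
\[
H^*_c([\Sh_{x,\nu}/N(\Qp)],\cL_t)\approx0.
\]
\end{prop}

\begin{proof}
The positive roots with $\langle\gamma,\nu\rangle=-1$ have heights $1,\dots,m$, one of each, where $m\geq1$. Let $\alpha$ be the simple one. The height filtration factors \eqref{eq:h} as a tower of $\mathbb G_a$-torsors
\[
[\Gr_{x,\nu}/N(\Qp)]=\cH_m\to\dots\to\cH_1\to\cH_0=\Bun_N(\cT_{x,\nu}).
\]

Let $\fa'_\nu\subset\fa_\nu$ be the height one quotients of $\cN_\nu'$ and $\cN_\nu$. They are vector bundles, and $\fa_\nu/\fa'_\nu$ is the line along $D_x$ corresponding to $\alpha$. The stack $\cH_1$ classifies a point of $\cH_0$ together with a reduction of its $\fa_\nu$-torsor to $\fa'_\nu$. The module $\cL_t$ is obtained by pushing this $\fa'_\nu$-torsor out along $t:\fa'_\nu\to\cO(1)$. So $\cL_t$ descends to $\cH_1$.

The map $t$ extends to $\fa_\nu\to\cO(1)(D_x)$. Since $t_\alpha$ is invertible along $D_x$, it induces an isomorphism $\fa_\nu/\fa'_\nu\to\cO(1)(D_x)|_{D_x}$. Hence on every geometric fibre of $\cH_1\to\cH_0$, the module $\cL_t$ is that of Lemma~\ref{lem:line}.

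Put $Y=\Sh_{x,\nu}$ and $\cZ_\nu=\Igs\times_{\Bun_G}\cH_0$. By \eqref{eq:igusa} we have $[Y/N(\Qp)]=\cZ_\nu\times_{\cH_0}\cH_m$. Consider
\[
\cW=Y\times_{\cZ_\nu}Y,
\]
with its action of $N(\Qp)^2$ and the module $\cL_t$ pulled back from the second factor. The quotient of $\cW$ by either copy of $N(\Qp)$ is $Y\times_{\cH_0}\cH_m$, a tower of $\mathbb G_a$-torsors over the other copy of $Y$. Using Lemma~\ref{lem:formal}(1), we compute $H^i_c([\cW/N(\Qp)^2],\cL_t)$ in two ways.

First divide by the first copy of $N(\Qp)$. Then $\cL_t$ is pulled back from the base of the tower. By Lemma~\ref{lem:formal}(2), the result is almost $H^{i-2m}_c([Y/N(\Qp)],\cL_t)$.

Now divide instead by the second copy. Then $\cL_t$ is pulled back from $\cH_1$. By Lemma~\ref{lem:formal}(2), the result is almost
\[
\varinjlim_jH_c^{i-2m+2}\big((Y/N_j)\times_{\cH_0}\cH_1,\cL_t\big).
\]
Each term is almost zero, by Lemmas~\ref{lem:formal}(3) and~\ref{lem:line}.
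\end{proof}

\begin{cor}\label{cor:open}
If $t$ is nondegenerate at $x$, there is a Hecke-equivariant isomorphism
\[
W_t(\Pi)\approx H^{n-1}_c([\Sh_{x,\mu}/N(\Qp)],\cL_t)_\fm.
\]
\end{cor}

\begin{proof}
By Lemma~\ref{lem:comparison} and the Hochschild--Serre spectral sequence,
\[
H^{n-1}(\Sh_x/N_j,\cL_t)_\fm\approx(\Pi\otimes R^+/\varpi)^{N_j=\psi_t}.
\]
Pass to the colimit over $j$, and apply excision and Proposition~\ref{prop:clean}.
\end{proof}

\subsection{Exchanging the legs}

For a leg $x$, define a meromorphic $T$-valued function on $\cY_S$ by
\[
\theta(x)=\prod_{i=0}^{f-1}\varphi^i\big(\mu(\ell(x))\big).
\]
It satisfies $\varphi(\theta(x))=\mu(p)\theta(x)$, and near $D_x$ it is $\mu(\ell(x))$ times a unit. Let $\cT$ be the $T$-bundle which is trivial on $\cY_S$ and has Frobenius $\mu(p)\varphi$. It does not depend on $x$, and $\theta(x)$ is an isomorphism $\cT\to\cT_{x,\mu}$. For $g\in\Gamma$ we have
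\[
\theta(gx)=\theta(x)a_g,\qquad\text{where }a_g=\mathrm{Nm}_{E/\Qp}\,\mu(\chi(g))\in T(\Qp).
\]

Let $\mathcal U$ be the space of $u\in\fa^*\otimes\bB(\Spa C)$ with $\varphi(u)\circ\Ad\mu(p)=pu$. Fix $u\in\mathcal U$ and put
\[
t(x)=u\circ\Ad\theta(x)\in\fa^*\otimes\bB(S)^{\varphi=p}.
\]
This has no poles, because $\mu$ is dominant. We have $t(gx)=t(x)\circ\Ad a_g$. So \S\ref{sub:W} gives isomorphisms
\begin{equation}\label{eq:localaction}
a_g^{-1}:W_{t(x)}(\pi)\longrightarrow W_{t(gx)}(\pi).
\end{equation}
These modules and maps depend only on the $G(\Qp)$-representation $\pi$.

\begin{thm}\label{thm:swap}
Let $x_1,x_2$ be legs such that $t(x_1)$ is nondegenerate at $x_2$ and $t(x_2)$ is nondegenerate at $x_1$. There is an isomorphism
\[
W_{t(x_2)}(\pi)\approx W_{t(x_1)}(\pi),
\]
natural in $S$ and compatible as $\varpi$ varies. When $x_2$ is replaced by $gx_2$, the map \eqref{eq:localaction} on the left corresponds on the right to the Galois action on $\pi$ of the image of $g$ in $\Gal_E$.
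\end{thm}

\begin{proof}
Put $\cZ=\Igs\times_{\Bun_G}\Bun_N(\cT)$. By \eqref{eq:igusa} and \eqref{eq:h}, the isomorphism $\theta(x)$ defines an $N(\Qp)$-torsor
\[
\iota_x:\Sh_{x,\mu}\to\cZ
\]
for every leg $x$.

Let $\fa_\cT$ be the twist of $\fa$ by $\cT$. Consider the homomorphism
\[
\omega=u\circ\Ad\big(\theta(x_1)\theta(x_2)\big):\fa_\cT\to\cO(1).
\]
A point of $\Bun_N(\cT)$ gives an $\fa_\cT$-torsor. Pushing it out along $\omega$ and taking sections gives a $\tG$-torsor. This defines a module $\cL_\omega$ on $\cZ$. Since
\[
\omega=t(x_2)\circ\Ad\theta(x_1)=t(x_1)\circ\Ad\theta(x_2),
\]
the equivariant pullbacks of $\cL_\omega$ along $\iota_{x_1}$ and $\iota_{x_2}$ are $\cL_{t(x_2)}$ and $\cL_{t(x_1)}$ respectively.

Let $\cW=\Sh_{x_1,\mu}\times_\cZ\Sh_{x_2,\mu}$. It is an $N(\Qp)$-torsor over each factor. Applying Lemma~\ref{lem:formal}(1) twice gives Hecke-equivariant isomorphisms
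\[
H^*_c([\Sh_{x_1,\mu}/N(\Qp)],\cL_{t(x_2)})\cong H_c^*([\cW/N(\Qp)^2],\cL_\omega)\cong H^*_c([\Sh_{x_2,\mu}/N(\Qp)],\cL_{t(x_1)}).
\]
By Corollary~\ref{cor:open} we get $W_{t(x_2)}(\Pi)\approx W_{t(x_1)}(\Pi)$. Now take the common kernel of the finitely many $y_i$. This gives the asserted isomorphism, because $W_t$ is left exact.

For the last assertion put $a=a_g$. Let $[a]$ be the automorphism of $\cZ$ which composes the identification of $T$-bundles with $a$. Directly from the definitions,
\[
[a]\circ\iota_{x_1}=\iota_{x_1}\circ a^{-1},\qquad[a]\circ\iota_{x_2}=\iota_{gx_2},\qquad[a]^*\cL_{\omega\circ\Ad a}=\cL_\omega.
\]
So $[a]$ carries the construction for $(x_1,x_2)$ to the construction for $(x_1,gx_2)$. On $\Sh_{x_1,\mu}$ it acts by $a^{-1}$, which induces \eqref{eq:localaction}. On $\Sh_{x_2,\mu}=\Sh_{gx_2,\mu}$ it is the identity. By Lemma~\ref{lem:comparison}, that identity induces the Galois action of $g$.
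\end{proof}

\section{Local--global compatibility}\label{sec:LGC}

In this section we choose $u$ so that Theorems~\ref{thm:W} and~\ref{thm:swap} both apply, and we deduce the main result. From now on $x_1$ is the tautological leg $\Spa C=\Spd\Cp$.

\subsection{The choice of a character}

\begin{lemma}\label{lem:u}
There is $u\in\mathcal U$ such that $t(x_1)$ satisfies \eqref{eq:psi} and no component $u_\alpha$ vanishes at $D_{x_1}$.
\end{lemma}

\begin{proof}
The map $\Ad\theta(x_1)$ embeds $\fa\otimes\cO$ in the twist $\fa'$ of $\fa$ by $\cT^{-1}$. The cokernel is the line along $D_{x_1}$ corresponding to $\alpha_0$, and $\mathcal U=\Hom(\fa',\cO(1))$. So an element $t$ has the form $t(x_1)$ for some $u$ exactly when $t_{\alpha_0}$ vanishes at $D_{x_1}$.

By \eqref{eq:c}, we can lift $c-c^{(p)}$ to $\beta\in\fa^*\otimes\cO_{\Cp}$ with $\beta_{\alpha_0}=0$. Let $(e_i)$ be a basis of $\fa$. The series $\varrho^{-1}\log(1+\varrho z)$ converges on the closed unit disc, has integral coefficients, and reduces to $z-z^p$. By Hensel's lemma there are $z_i\in\cO_{\Cp}$ lifting $c(e_i)$ with
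\[
\log(1+\varrho z_i)=\varrho\beta(e_i).
\]
Choose $\eta_i\in\tG(C)$ with $\eta_i^\sharp=1+\varrho z_i$, and define $t$ by $t(p^2e_i)=\log[\eta_i]$.

The value of $t$ at $D_{x_1}$ is a multiple of $\beta$. So $t=t(x_1)$ for some $u_0\in\mathcal U$. Moreover $(\eta_i-1)^\sharp\equiv\varrho z_i$ modulo $p$, and $|p|<|\varrho|$ since $p>2$. This gives \eqref{eq:psi}.

The bundle $\fa'$ embeds in $\fa\otimes\cO(D_{x_1})$, so $\mathcal Hom(\fa',\cO(1))$ has nonnegative slopes. It is therefore generated by its global sections. A $\Qp$-vector space is not a finite union of proper subspaces. So some $u_1\in\mathcal U$ has no component vanishing at $D_{x_1}$. Take $u=u_0+p^mu_1$ with $m$ large.
\end{proof}

We fix this $u$. It depends only on the local data.

\subsection{Recovering the Galois representation}

Let $\Sigma\subset\cY_C$ be the zero set of $\prod_\alpha t(x_1)_\alpha$. It is a discrete $\varphi$-stable set of classical points, and it contains $D_{x_1}$. The diamond of $\cY_C$ is $\Spa C\times_k\Spd E$. Let
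\[
\Omega\subset\Spa C\times_k\Spd\Cp
\]
be the preimage of $\cY_C\setminus\Sigma$. It is stable under the action of $\Gamma$ on the second factor.

A map $S\to\Omega$ gives a leg $x_2$ at which $t(x_1)$ is nondegenerate. Each $t(x_2)_\alpha$ is $u_\alpha$ times a product of Frobenius translates of $\ell(x_2)$. None of these factors vanishes along $D_{x_1}$. So Theorem~\ref{thm:swap} applies to $(x_1,x_2)$.

\begin{lemma}\label{lem:constant}
Let $L/E$ be a finite extension. Every section of $\cO^\flat$ on $\Omega$ which is invariant under $\Gal_L\times\Z$ lies in $C$.
\end{lemma}

\begin{proof}
The quotient $\Omega/\Gal_L$ is the diamond of $(\cY_C\setminus\Sigma)\times_EL$. This curve has finitely many connected components, and $\Z$ permutes them transitively. So it suffices to show that a section $h$ of $\cO^\flat$ on one component is constant.

The curve becomes perfectoid over the completed cyclotomic extension of $L$. By descent, $h$ is a sequence $(h_0,h_1,\dots)$ of analytic functions on the component, with $h_{i+1}^p=h_i$. The residue field at a classical point $y$ has tilt $C$. After subtracting a constant from $h$, we may assume that $h(y)=0$. Then $h_0=h_i^{p^i}$ vanishes to infinite order at $y$.

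The component is connected, and it is covered by affinoids whose rings are principal ideal domains \cite[Corollary II.1.12]{FS}. Hence $h_0=0$, and so $h=0$.
\end{proof}

\begin{thm}\label{thm:main}
Assume hypothesis \ref{h1} of Theorem~\ref{thm:intro}. Then $\bV$ is a nonzero finite-dimensional representation of $\Gal_F$ which embeds in a direct sum of copies of $\Pi[\fm]$. The isomorphism class of $\bV|_{\Gal_E}$ depends only on the isomorphism class of the $G(\Qp)$-representation $\Pi[\fm]$.
\end{thm}

\begin{proof}
Here $\bV$ is formed with $t=t(x_1)$, and the first assertion was proved in \S\ref{sec:vectors}.

Let $S\to\Omega$ be strictly totally disconnected. The ring $R^+/\varpi$ is flat over $\cO_C/\varpi$. So the module $W_{t(x_1)}(\pi)$ over $S$ is the base change of the same module over $\Spa C$. Theorems~\ref{thm:W} and~\ref{thm:swap} give
\[
W_{t(x_2)}(\pi)\approx\bV\otimes_\F R^+/\varpi.
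\]
This is natural in $S$ and compatible in $\varpi$. It carries the maps \eqref{eq:localaction} to the action of $\Gamma$ on $\bV$ through $\Gal_E$.

Let $\pi'$ and $\bV'$ come from a second global situation, and suppose that $\pi\cong\pi'$ as representations of $G(\Qp)$. The left sides are then isomorphic, compatibly with \eqref{eq:localaction}. We obtain natural $\Gamma$-equivariant isomorphisms
\[
\bV\otimes R^+/\varpi\approx\bV'\otimes R^+/\varpi.
\]
In the limit over $\varpi$ they give an invertible element of $\Hom_\F(\bV,\bV')\otimes R$. Strictly totally disconnected spaces form a basis of the v-site. So these elements glue to an invertible $\Gamma$-invariant section
\[
\gamma\in\Hom_\F(\bV,\bV')\otimes_\F\cO^\flat(\Omega).
\]

Choose a finite extension $L/E$ such that $\Gal_L$ acts trivially on $\bV$ and $\bV'$. The entries of $\gamma$ are invariant under $\Gal_L\times\Z$, so they lie in $C$ by Lemma~\ref{lem:constant}. Thus $\gamma$ is a $\Gal_E$-equivariant isomorphism $\bV\otimes C\to\bV'\otimes C$, where $\Gal_E$ acts trivially on $C$. By the Noether--Deuring theorem, $\bV|_{\Gal_E}\cong\bV'|_{\Gal_E}$.
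\end{proof}

\begin{cor}\label{cor:main}
Suppose that $\rbar$ and $\rbar'$ satisfy hypotheses \ref{h1} and \ref{h2} of Theorem~\ref{thm:intro}. If $\pi(\rbar)\cong\pi(\rbar')$, then $\rbar|_{\Gal_E}\cong\rbar'|_{\Gal_E}$.
\end{cor}

\begin{proof}
By \ref{h2} we have $\Pi[\fm]\cong\rbar\otimes\pi(\rbar)$, and similarly for $\rbar'$. So the two eigenspaces are isomorphic as representations of $G(\Qp)$. By Theorem~\ref{thm:main}, $\bV\cong\rbar^{\oplus m}$ and $\bV'\cong(\rbar')^{\oplus m'}$ with $m,m'\geq1$, and these are isomorphic over $\Gal_E$. Comparing dimensions gives $m=m'$. The Krull--Schmidt theorem finishes the proof.
\end{proof}

\end{document}
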